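\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LI}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\Ft}{\tilde{F}}
\newcommand{\Nb}{\overline{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rec}{rec}
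\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{Hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\title[Exceptional zeros of Gan--Gross--Prasad periods]{Exceptional zeros of Gan--Gross--Prasad periods and cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the exceptional zero conjecture for the anticyclotomic $p$-adic $L$-functions of Rankin--Selberg products of ranks $n$ and $n+1$ over a CM field, for every $n$.
The representations have minimal weight and are ordinary at a set of split primes above $p$.
A single prime may contribute up to $n$ zeros to the $p$-adic period.
The leading term is the classical period times Greenberg's $\LI$-invariant.

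The proof also applies to root number $-1$, over totally real fields other than $\Q$.
There it expresses the leading term of the anticyclotomic family of diagonal cycles through the Abel--Jacobi class of the diagonal cycle.
Both results are specializations of a formula in the full Hida family.
For symmetric powers of elliptic curves we deduce exact orders of vanishing.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $A/\Q$ be an elliptic curve with split multiplicative reduction at $p$ and Tate period $q_A$.
Let $\Ft$ be an imaginary quadratic field in which $p$ splits and over which $A$ has root number $+1$.
Under a condition on the conductor, Bertolini and Darmon \cite{BD96} constructed an element $\Theta$ of the anticyclotomic Iwasawa algebra that interpolates toric periods.
Its interpolation factor vanishes at the trivial character, so $\Theta$ lies in the augmentation ideal $I$.
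They proved in \cite{BD99} that
\begin{align}\label{basic}
\Theta\equiv \frac{\rec_p(q_A)}{\ord_p(q_A)}\cdot\PP \pmod{I^2},
\end{align}
where $\PP$ is a period whose square is essentially $L(A/\Ft,1)$.
This is the anticyclotomic form of the exceptional zero conjecture of Mazur, Tate and Teitelbaum \cite{MTT}.
It was extended to higher weights in \cite{BDIS} and to Hilbert modular forms in \cite{BG}, \cite{Mol} and \cite{Xie}, and Hsieh \cite{Hs} gave a proof using Hida families.
For root number $-1$ the period is replaced by a Heegner point; see Castella \cite{Cas} and the conjectures of Disegni \cite{Dis}.\\

These results concern the case $n=1$ of the Gan--Gross--Prasad pair $\mathrm{U}(n)\subset\mathrm{U}(n)\times\mathrm{U}(n+1)$.
For general $n$ the element $\Theta$ was constructed by Y.~Liu \cite{Liu}; see also \cite{Loe}, \cite{LRZ} and \cite{HY}.
It is a measure when the root number is $+1$ and an Iwasawa cohomology class when it is $-1$.
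Its value at a character $\eta$ of finite order has the form $\EE(\eta)\PP^\Sigma_\eta$.
Here $\PP^\Sigma_\eta$ is a period or an Abel--Jacobi class, with the local factors at a set $\Sigma$ of primes above $p$ removed.
D.~Liu and Sun \cite{LS} computed the factor $\EE(\eta)$ and located its zeros.
To our knowledge, no formula for the leading term of $\Theta$ at these zeros was known for $n\geq 2$.
(In the cyclotomic direction, see \cite{BGW} for a recent result on $\GL_3$.)

Let $e$ be the order of vanishing of $\EE$ at the trivial character, and let $\EE^{\ast}\neq 0$ be what remains after the vanishing Euler factors are deleted.
Our main result, Theorem \ref{main}, is the formula
\begin{align}\label{mainformula}
\Theta\equiv \LI(\pi)\cdot\EE^{\ast}\cdot\PP^\Sigma_{1}\pmod{I^{e+1}}
\end{align}
for all $n$ and both root numbers.
The element $\LI(\pi)\in I^e/I^{e+1}$ is the determinant of Tate periods prescribed by the conjectures of \cite{MTT} and of Greenberg \cite{Gr}, with the anticyclotomic reciprocity map in place of the logarithm.
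Theorem \ref{Lfunction} gives the resulting formula for the $p$-adic $L$-function.
We need no hypothesis on $p$, on the residual representation or on the geometry of the Hida family.\\

The new difficulty for $n\geq 2$ is that one prime can produce several zeros, which are linked to each other.
In Section \ref{local} we organize them by means of a chain of $2n$ minors on $\GL_n\times\GL_{n+1}$.
Two consecutive minors determine a simple root, and the exceptional zeros correspond to $e$ disjoint pairs of consecutive minors.\\

In Section \ref{families} we attach an improved class in the Hida family to each set of exceptional minors, no two of which are consecutive.
These classes satisfy two kinds of relations (Proposition \ref{relations}).
The first removes an Euler factor.
The second exchanges a minor for its neighbour, and holds because the Steinberg representation has no spherical vector.\\

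In Section \ref{leading} we encode the improved classes in a tensor with one factor for each exceptional pair.
Each exchange forces one of the factors to be a Tate period.
This determines the leading term in the whole Hida family (Theorem \ref{Hida}).
In Section \ref{applications} we specialize to the anticyclotomic direction, and we show that $\LI(\pi)\neq 0$ for symmetric powers of elliptic curves.\\

Several of our tools come from earlier work.
Improved $p$-adic $L$-functions go back to Greenberg and Stevens \cite{GS}.
Products of local augmentation ideals were used for zeros of higher order by Spie\ss{} and Dasgupta--Spie\ss{} (\cite{Sp}, \cite{DS}).
Lemma \ref{presentation} is a variant of the presentations of principal series in \cite{Ol} and \cite{KS}.
Gehrmann and Rosso \cite{GR} combined such presentations with freeness over weight space to obtain the $\LI$-invariant of a simple root from first order deformations.
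Our exchange argument adapts this technique to periods.

\subsection*{Notations}
We fix a prime $p$, an isomorphism $\overline{\Q}_p\cong\C$ and a sufficiently large finite extension $E$ of $\Q_p$ with ring of integers $\OO$.
For a $p$-adic field $F_v$ we fix a uniformizer $\varpi_v$ and write $\OO_v$ for the valuation ring.
Uniformizers correspond to geometric Frobenius elements, and $\varepsilon$ is the cyclotomic character.
Kummer theory identifies $H^1(F_v,E(1))$ with $F_v^\times\widehat\otimes E$, which we write additively.

\subsection*{The setup}
Let $\Ft$ be a CM field with maximal totally real subfield $F$.
Let $\Sigma$ be a non-empty set of primes of $F$ above $p$ that split in $\Ft$, and choose a prime of $\Ft$ above each of them.
Let $V_n$ be a hermitian space of dimension $n\geq 1$ over $\Ft$, and let $V_{n+1}=V_n\oplus\Ft\mathbf{e}$ with $\mathbf{e}$ of length one.
Embed $\mathbf{H}=\mathrm{U}(V_n)$ diagonally in $\mathbf{G}=\mathrm{U}(V_n)\times\mathrm{U}(V_{n+1})$.
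We treat two cases together.
\begin{itemize}
\item In the \emph{definite case} $V_n$ is totally positive definite. We put $m=d=0$.
\item In the \emph{indefinite case} $F\neq\Q$, and $V_n$ has signature $(n-1,1)$ at one real place and $(n,0)$ at the others. We put $m=2n-1$ and $d=n$.
\end{itemize}
We write $G=\prod_{v\in\Sigma}\GL_n(F_v)\times\GL_{n+1}(F_v)$ and $H=\prod_{v\in\Sigma}\GL_n(F_v)$ for the groups of points at $\Sigma$.
Objects belonging to the two factors of $\mathbf G$ carry one and two primes, respectively.
Let $B=TN$ be the upper triangular Borel subgroup of $G$.
A subscript $0$ denotes integral points, and $T_r\subset T_0$ is the kernel of reduction modulo $p^r$.
For a smooth character $\chi$ of $T$ we realize the unnormalized induction $\Ind_B^G\chi$ on the locally constant functions $f$ on $G/N$ with $f(yt)=\chi(t)^{-1}f(y)$.

``Cohomological'' always refers to trivial coefficients.
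Let $\pi$ be the finite part of a cohomological automorphic representation of $\mathbf{G}$ whose base change $\Pi=\Pi'\boxtimes\Pi''$ to $\Ft$ is cuspidal.

\begin{Hyp}[Ord]
The representation $\pi_\Sigma$ is a quotient of $\Ind_B^G\chi$ for a smooth character $\chi\colon T\to\OO^\times$.
\end{Hyp}

For example, $\chi=1$ corresponds to the Steinberg representation.
We use the following consequences of base change (\cite{Mok}, \cite{KMSW}) and local-global compatibility (\cite{Ca1}, \cite{Ca2}).
\begin{itemize}
\item[(A1)] Let $\sigma$ be a cohomological automorphic representation of $\mathrm{U}(V_\nu)$, where $\nu\in\{n,n+1\}$.
It has an associated semisimple $\nu$-dimensional representation $\rho_\sigma$ of $\Gal_{\Ft}$, whose Frobenius traces at almost all split primes are the Hecke eigenvalues of $\sigma$.
At $v\in\Sigma$ it is de Rham with the Hodge--Tate weights of $1\oplus\varepsilon^{-1}\oplus\dots\oplus\varepsilon^{1-\nu}$.
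Up to semisimplification, its Weil--Deligne representation corresponds to $\sigma_v\otimes|\det|^{(1-\nu)/2}$.
\item[(A2)] Suppose that $\sigma$ agrees with $\pi'$ or $\pi''$ at almost all places.
Then it does so at every $v\in\Sigma$, and $\sigma_\infty$ is in the discrete series.
Moreover $\sigma_v$ is tempered, and the correspondence in (A1) respects monodromy operators.
\end{itemize}

Fix a neat level $K^\Sigma$ outside $\Sigma$ at which $\pi^\Sigma$ has invariants.
For a compact open subgroup $K\subset G$ let $X_K$ be the Shimura set or Shimura variety of level $K^\Sigma K$.
In the indefinite case it is smooth and projective of dimension $m$ over $\Ft$.
We define $X^{\mathbf H}_{K_H}$ for $K_H\subset H$ in the same way, with level $K^\Sigma\cap\mathbf{H}(\A^{\Sigma,\infty})$ outside $\Sigma$.

Finally, divide $\mathrm{U}(1)(F)\backslash\mathrm{U}(1)(\A^\infty)$ by the maximal compact subgroup outside $\Sigma$ and then by torsion.
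The result is a finite free $\Z_p$-module $\Gamma$, the anticyclotomic Galois group.
It comes with maps $\rec_v\colon F_v^\times\cong\mathrm{U}(1)(F_v)\to\Gamma$ for $v\in\Sigma$.
Let $I$ be the augmentation ideal of $\OO[[\Gamma]][1/p]$, so that $I^e/I^{e+1}=\Sym^e(\Gamma\otimes_{\Z_p}E)$.

\section{Ordinary representations and $\LI$-invariants}\label{local}
We introduce coordinates on an open part of $H\backslash G/N$ and use them to index the exceptional zeros.

\subsection{A chain of minors}
In this subsection $G$, $H$, $T$ and $N$ denote the split group schemes over $\Z$.
For $g=(g',g'')$ let $g'_i$ and $g''_j$ be the columns of the two matrices.
We regard all of them as vectors of length $n+1$, with $\mathbf e$ the last basis vector.
For $0\leq i\leq n$ put
\begin{align*}
\Delta_{2i}(g)&=\det(g'_1,\dots,g'_i,g''_1,\dots,g''_{n+1-i}),\\
\Delta_{2i+1}(g)&=\det(g'_1,\dots,g'_i,\mathbf{e},g''_1,\dots,g''_{n-i}).
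\end{align*}
Then $\Delta_0=\det g''$ and $\Delta_{2n+1}=\det g'$ are invertible.
The functions $x_k=\Delta_k/\Delta_0$ are invariant under $H$ on the left and $N$ on the right.
We write $x=(x_1,\dots,x_{2n+1})$.

Define cocharacters $\beta_1,\dots,\beta_{2n+1}$ of $T$ by listing their non-trivial entries:
\[
\beta_{2i}(s)\colon\ t'_i=t''_{n+1-i}=s,\qquad
\beta_{2i-1}(s)\colon\ t'_i=t''_{n+2-i}=s^{-1},
\]
where $t'_{n+1}$ is omitted.
Right multiplication by $\beta_k(s)$ multiplies $x_k$ by $s$ and fixes the other $x_l$.
In particular the $\beta_k$ form a basis of the cocharacter lattice.
The simple coroots are exactly the sums $\alpha_k^\vee=\beta_k+\beta_{k+1}$ for $1\leq k\leq 2n-1$.
Let $\SL_{2,k}\subset G$ be the subgroup attached to the root $\alpha_k$.

\begin{Lem}\label{torsor}
Let $A$ be a local ring, and let $\xi\in A^{2n}\times A^\times$ have no two consecutive entries in the maximal ideal.
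Then $H(A)\times N(A)$ acts simply transitively on the set $\{g\in G(A)\mid x(g)=\xi\}$, which is non-empty.
\end{Lem}
\begin{proof}
Consider matrices with rows $r_0,\dots,r_s$ and $c$ columns, where $c\in\{s,s+1\}$.
We allow adding multiples of $r_i$ to $r_j$ for $1\leq i<j$, and adding multiples of a column to a later one.
These operations generate a product of two unipotent groups.
Let $D_{2j}$ be the leftmost maximal minor of the rows $r_1,\dots,r_j$, and $D_{2j+1}$ that of the rows $r_0,\dots,r_j$.
We claim that the matrices with prescribed values of $D_1,\dots,D_{s+c}$, no two consecutive ones being non-units, form one free orbit.

This is clear for $s+c\leq 1$.
Otherwise $D_1$ or $D_2$ is a unit, and we use induction.
If $D_2$ is a unit, use it to clear the rest of $r_1$ and the first entries of $r_2,\dots,r_s$.
The operations preserving this form are those of the matrix obtained by deleting $r_1$ and the first column.
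That matrix has type $(s-1,c-1)$ and minors $\pm D_{k+2}/D_2$.
If $D_1$ is a unit, use it to clear the rest of $r_0$, delete $r_0$ and transpose.
The remaining operations are those of a matrix of type $(c-1,s)$.
Its minors are $D_{k+1}$ for odd $k$ and $D_{k+1}/D_1$ for even $k$.
This proves the claim.

Now identify $H(A)\backslash G(A)$ with $\GL_{n+1}(A)$ via $g\mapsto\diag(g',1)^{-1}g''$, and reverse the order of the rows.
Then $N(A)$ acts by the operations of type $(n,n+1)$, and $D_k=\pm\Delta_{2n+1-k}/\Delta_{2n+1}$.
\end{proof}

\begin{Lem}\label{pluecker}
Let $1\leq k\leq 2n-1$.
The minors $\Delta_l$ with $l\neq k,k+1$ are right invariant under $\SL_{2,k}$.
The product $\Delta_{k-1}\Delta_{k+2}$ lies in the ideal generated by $\Delta_k$ and $\Delta_{k+1}$.
\end{Lem}
\begin{proof}
Such a $\Delta_l$ involves both or neither of the two columns on which $\SL_{2,k}$ acts.
For the second claim let $i=\lceil k/2\rceil$ and put $[a,b]=\det(g'_1,\dots,g'_{i-1},g''_1,\dots,g''_{n-i},a,b)$.
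Apply the three-term Pl\"ucker relation for this bracket to $g'_i$, $g''_{n+1-i}$, $\mathbf e$ and a fourth vector.
The fourth vector is $g''_{n+2-i}$ if $k$ is odd and $g'_{i+1}$ if $k$ is even.
\end{proof}

From now on indices range over $\Sigma\times\{1,\dots,2n+1\}$.
We still denote them by $k$, write $v$ for the underlying prime, and write $k+1$ for the next index at the same prime.

\subsection{Compact induction and principal series}
Let $P_k\supset B$ be the parabolic subgroup of $G$ whose Levi subgroup has derived group $\SL_{2,k}$.
Let $Q=LN_Q$ be either $B$ or some $P_k$, and let $\Nb_Q$ be the opposite unipotent radical.
For $r\geq 1$ put
\[
K_{Q,r}=\{g\in G_0\mid g\bmod p^r\ \text{lies in}\ \Nb_QL^{\mathrm{der}}\},\qquad K_r=K_{B,r}.
\]
Let $T'\subset T_0$ be a closed subgroup.
The group $K=K_{Q,r}T'$ has an Iwahori decomposition $\Nb_{Q,0}L'N_{Q,r}$ with $L'=L^{\mathrm{der}}_0T_rT'$.
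If $t$ is central in $L$ and $t\Nb_{Q,0}t^{-1}\subset\Nb_{Q,0}$, the double coset $KtK$ defines the endomorphism
\[
U_t\colon gK\longmapsto\sum_{u\in\Nb_{Q,0}/t\Nb_{Q,0}t^{-1}}gutK
\]
of $\Z[G/K]$.
Fix such an element $t_Q$ that contracts $\Nb_Q$ strictly, and write $U_Q=U_{t_Q}$.

\begin{Lem}\label{presentation}
Sending $gK$ to the characteristic function of $gKN_Q$ induces a $G$-equivariant isomorphism
\[
\Z[G/K][U_Q^{-1}]\xrightarrow{\ \cong\ }C_c^\infty(G/L'N_Q,\Z).
\]
Under it, $U_t$ corresponds to translating subsets by $t$ on the right.
\end{Lem}
\begin{proof}
The last claim follows from the Iwahori decomposition.
Write $t=t_Q$.
Every compact open subset of $G/L'N_Q$ is a disjoint union of $G$-translates of the sets $t^a\Nb_{Q,0}t^{-a}L'N_Q=t^aKN_Qt^{-a}$.
This gives surjectivity.

Let $\xi\in\Z[G/K]$ map to zero.
Then $U_Q^a\xi$ is a combination of cosets $gt^aK$ with $g$ in a compact set independent of $a$.
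It suffices to show that, for large $a$, two such cosets are equal as soon as their images in $G/L'N_Q$ meet.
If $gt^aKN_Q$ meets $t^aKN_Q$, then $g=\bar u\,l\,u\,\bar u'$ with $\bar u,\bar u'\in t^a\Nb_{Q,0}t^{-a}$, $l\in L'$ and $u\in N_Q$.
When $g$ stays in a compact set, so does $u$.
For large $a$ we therefore have $u\in t^aN_{Q,r}t^{-a}$, and hence $g\in t^aKt^{-a}$.
\end{proof}

Under these isomorphisms, the projections that lower $r$ or enlarge $T'$ become the trace maps for the groups $L'$.
The \emph{ordinary part} of a module is the part on which $U_Q$ has unit eigenvalues.

\begin{Lem}\label{ordinary}
Let $\sigma$ be an irreducible smooth representation of $G$ over $\overline{\Q}_p$.
\begin{enumerate}
\item[(i)] The ordinary part of $\sigma^{K_r}$ has dimension at most one.
A unit-valued character $\chi$ of $T/T_r$ occurs in it if and only if $\sigma$ is a quotient of $\Ind_B^G\chi$.
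\item[(ii)] If $\sigma$ is a generic quotient of $\Ind_B^G\chi$, with $\chi$ unit-valued and $\chi\circ\alpha_k^\vee=1$, then the ordinary part of $\sigma^{K_{P_k,r}}$ is zero.
\end{enumerate}
\end{Lem}
\begin{proof}
By Lemma \ref{presentation}, a $\chi$-eigenvector in $\sigma^{K_r}$ is the same as a $G$-map from $C_c^\infty(G/T_rN)\otimes_T\chi=\Ind_B^G\chi$ to $\sigma$.
For an admissible representation, the part of the $K$-invariants on which $U_Q$ is invertible is the space of $L'$-invariants in the Jacquet module for $\Nb_Q$ (\cite{Css}, \S4).
Consider the Bruhat filtration of this Jacquet module for $\Ind_B^G\chi$ (\cite{Css}, \S6.3).
The open cell contributes an unramified twist of $\Ind_{B\cap L}^L\chi$, on which $U_Q$ acts by $\chi(t_Q)$.
On the other cells the eigenvalues of $U_Q$ are units times positive powers of $p$.
This proves (i).

In (ii) the character $\chi$ extends to $P_k$.
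The subrepresentation $\Ind_{P_k}^G\chi$ is not generic, so it maps to zero in $\sigma$.
Its open cell contributes the one-dimensional subrepresentation of $\Ind_{B\cap L}^L\chi$.
The quotient is a twist of the Steinberg representation, which has no $\SL_2(\OO_v)$-invariants.
\end{proof}

\subsection{Exceptional pairs}\label{pairs}
Let $\sigma$ be as in (A1), and suppose that $\sigma_v$ is a quotient of the induction of unit-valued characters $(\chi_1,\dots,\chi_\nu)$.
The Weil--Deligne representation of $\rho_\sigma$ at $v$ has constituents $\chi_i|\cdot|^{i-\nu}$, so its Newton and Hodge polygons agree.
Hence (cf.~\cite{Ger}) the restriction of $\rho_\sigma$ to $\Gal_{F_v}$ has a full flag.
Starting with the subrepresentation, the graded pieces are
\begin{align}\label{flag}
\chi_\nu,\quad \chi_{\nu-1}\varepsilon^{-1},\quad\dots,\quad\chi_1\varepsilon^{1-\nu}.
\end{align}

Now let $\sigma$ be $\pi'$ or $\pi''$.
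Call a maximal interval of indices on which $\chi_i$ is constant a \emph{run}.
The cuspidal support of $\sigma_v$ consists of the characters $\chi_i|\cdot|^{i-(\nu+1)/2}$.
Their $p$-adic valuations show that two of them differ by $|\cdot|$ exactly when they are neighbours in a run.
Since $\sigma_v$ is tempered, it is induced from unitary twists of Steinberg representations, one for each run.
By (A2), the monodromy operator links any two neighbours in a run.

Thus, if $\chi\circ\alpha_k^\vee=1$, the two graded pieces belonging to $\alpha_k$ define a non-crystalline class in $H^1(F_v,E(1))$.
We let
\[
q_k\in F_v^\times\widehat\otimes E
\]
be its unique multiple with $\ord_v(q_k)=1$.
We put
\[
\ZZ=\{k\in\Sigma\times\{1,\dots,2n\}\mid\chi\circ\beta_k=1\}.
\]

\begin{Lem}\label{even}
Every maximal interval in $\ZZ$ has an even number of elements.
\end{Lem}
\begin{proof}
Place $k$ at the point $(i,j)=(\lceil k/2\rceil,n+1-\lfloor k/2\rfloor)$, so that $\chi\circ\beta_k=(\chi'_i\chi''_j)^{\pm1}$.
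Inside $[1,n]\times[1,n+1]$, the even indices fill the line $i+j=n+1$ and the odd ones fill the line $i+j=n+2$.
A maximal interval in $\ZZ$ consists of all indices placed in a rectangle, namely a product of two runs with $\chi'_i\chi''_j=1$.
On this rectangle the product of the characters in the two cuspidal supports is $|\cdot|^{i+j-n-3/2}$.
By temperedness the exponent vanishes at the centre of the rectangle.
Reflection in the centre therefore interchanges the two lines.
\end{proof}

So $\ZZ$ is in a unique way a disjoint union of pairs $\{k,k+1\}$.
We call them the \emph{exceptional pairs}.
Let $e_v$ be their number at $v$, and let $e=\sum_ve_v$.
For $l\in\{k,k+1\}$ we write $q_{[l]}=q_k$.
The set $S$ of odd indices in $\ZZ$ contains one element of each pair.

\begin{Def}
The $\LI$-invariant of $\pi$ is $\LI(\pi)=\prod_{k\in S}\rec_v(q_{[k]})\in I^e/I^{e+1}$.
\end{Def}

\begin{Rem}
This is the determinant used in \cite{MTT} and \cite{Gr}.
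Indeed, at $v$ the representation $\rho_{\pi'}\otimes\rho_{\pi''}(n)$ has graded pieces $\chi'_i\chi''_j\varepsilon^{i+j-n-1}$.
Its exceptional subquotient is an extension of $E^{e_v}$ by $E(1)^{e_v}$.
The summands are indexed by the even and the odd elements of $\ZZ$ at $v$, respectively.
The extension is given by a square matrix $\mathbf q_v$ over $F_v^\times\widehat\otimes E$.
Its entry for $\{k,k+1\}$ is a non-zero multiple of $q_k$, and its other entries vanish.
An interval has only one decomposition into consecutive pairs, so
\[
\LI(\pi)=\prod_{v\in\Sigma}\frac{\det(\rec_v\mathbf q_v)}{\det(\ord_v\mathbf q_v)}.
\]
\end{Rem}

\section{Diagonal cycles in Hida families}\label{families}
We construct the improved classes and prove the relations between them.
A $G$-map $\Z[G/K]\to\Z[G/K']$ defines a finite \'etale correspondence from $X_K$ to $X_{K'}$.
We always let it act covariantly, on cycles as well as on cohomology.

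\subsection{Ordinary cohomology}
Put $\Lambda=\OO[[T_0]]$ and
\[
M_Q^i(T')=\varprojlim_r H^i(X_{K_{Q,r}T'}\otimes\overline{\Q},\OO(d))^{\mathrm{ord}},\qquad M_Q^i=M_Q^i(\{1\}).
\]
By Lemma \ref{presentation}, the module $M^i_Q(T_r)$ is the ordinary cohomology of level $K_{Q,r}$.
Let $T'_Q$ be the image of $T'$ in $T_0/(T_0\cap L^{\mathrm{der}})$.
The limit of the homological Cartan--Leray spectral sequences of the coverings $X_{K_{Q,r}}\to X_{K_{Q,r}T'}$ is a Hecke equivariant spectral sequence
\begin{align}\label{spectral}
H_j(T'_Q,M_Q^i)\Longrightarrow M_Q^{i-j}(T').
\end{align}
Descending induction on $i$ and the topological Nakayama lemma show that the $M_Q^i$ are finitely generated over $\Lambda$.

Let $\T^\Sigma$ be the spherical Hecke algebra over $\Lambda$, outside a finite set of places.
Together, $\pi$ and $\chi|_{T_0}$ define a homomorphism $\T^\Sigma\to E$.
A subscript $\pi$ means that we invert $p$ and complete at its kernel.
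This is an exact operation on $\T^\Sigma$-modules that are finitely generated over $\Lambda$.
Let $(R_0,\m_0)$ be the completion of $\Lambda[1/p]$ at $\chi$, and put
\[
M=(M_B^m)_\pi,\qquad M_0=M/\m_0M.
\]

\begin{Pro}\label{control}
Let $T'\subset T_0$ be a closed subgroup on which $\chi$ is trivial.
\begin{enumerate}
\item[(i)] The $R_0$-module $M$ is finite free.
The module $M_B^i(T')_\pi$ vanishes for $i\neq m$, and is the module of $T'$-coinvariants of $M$ for $i=m$.
\item[(ii)] On $M_0$ the spherical Hecke operators act by scalars, and $U_t$ acts by $\chi(t)$.
\item[(iii)] If $\chi\circ\alpha_k^\vee=1$, then $M_{P_k}^i(T')_\pi=0$ for all $i$.
\end{enumerate}
\end{Pro}
\begin{proof}
Take $r$ large.
By Matsushima's formula, (A2) and Lemma \ref{ordinary}, the module $M_B^i(T_r)_\pi$ vanishes for $i\neq m$, and the operators act on it as in (ii) for $i=m$.
In the situation of (iii) the same results give $M_{P_k}^i(T_r)_\pi=0$ for all $i$.

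Suppose that $i$ is maximal with $(M_Q^i)_\pi\neq0$.
Then the corner term of \eqref{spectral} for $T_r$ is non-zero and survives.
Hence $Q=B$ and $i=m$, and (iii) follows.
For $Q=B$ the terms are $\Tor_j^{R_0}(E,(M_B^i)_\pi)$.
The term $\Tor_1^{R_0}(E,M)$ survives in degree $m-1$, so it vanishes and $M$ is free.
The corner argument now applies to the largest $i<m$ with $(M_B^i)_\pi\neq0$, and shows that there is none.
The remaining claims follow from \eqref{spectral}.
\end{proof}

The operators $U_t$ extend to an action $t\mapsto[t]$ of $T$ on $M$.
Choose $u_{v,1},\dots,u_{v,[F_v:\Q_p]}\in\OO_v^\times$ that form a $\Z_p$-basis modulo torsion.
Put
\[
b_k=\frac{[\beta_k(\varpi_v)]}{\chi(\beta_k(\varpi_v))},\qquad a_k=1-b_k,\qquad
w_{k,j}=\frac{[\beta_k(u_{v,j})]}{\chi(\beta_k(u_{v,j}))}-1.
\]
Then $R_0$ is the power series ring over $E$ in the $w_{k,j}$.
By (ii), $M$ is a module over the power series ring $R=R_0[[a_k]]$ in all the $a_k$.
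If $\m$ is the maximal ideal of $R$, then $M_0=M/\m M$.
For $J\subset\ZZ$ let $T_J=\prod_{k\in J}\beta_k(\OO_v^\times)$, and let $\w_J\subset R$ be the ideal generated by the $w_{k,j}$ with $k\in J$.
Thus $M_B^m(T_J)_\pi=M/\w_JM$.

For a module $W$ we put $\HH(W)=W$ in the definite case.
In the indefinite case $\HH(W)$ is the continuous cohomology group $H^1(\Ft,W)$.
In that case $M_0$ is pure of weight $-1$.
By the Artin--Rees lemma, no $R[\Gal_{\Ft}]$-subquotient of a power of $M$ has non-zero Galois invariants.
So in both cases $\HH$ is left exact on such subquotients.

\subsection{Improved classes}
Normalize the Haar measure of $H$ by $\vol(H_0)=1$.
Given $gK\in G/K$, choose a compact open subgroup $K_H\subset H\cap gKg^{-1}$.
Let $\per(gK)$ be $\vol(K_H)$ times the push-forward of the fundamental cycle along the finite map
\[
X^{\mathbf H}_{K_H}\longrightarrow X_K,\qquad h\longmapsto hg.
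\]
This is independent of $K_H$, and defines a map from $\Z[G/K]$ to the group $Z^d(X_K)\otimes\Q$ of cycles of codimension $d$.
The map is $H$-invariant.
Taking $K_H$ small shows that it commutes with correspondences.
Taking $K_H=H_0\cap gKg^{-1}$ shows that the sum over an $H_0$-orbit has integral image.
By Lemma \ref{presentation} we obtain $H$-invariant maps
\[
\per\colon C_c^\infty(G/L'N_Q,\Z)\longrightarrow Z^d(X_{K_{Q,r}T'})[U_Q^{-1}]\otimes\Q .
\]
An $H_0$-invariant function is represented by an $H_0$-invariant element of $\Z[G/K]$, after applying a large power of $U_Q$.
Its image therefore lies in the torsion-free subgroup $Z^d(X_{K_{Q,r}T'})[U_Q^{-1}]$.

A trace compatible sequence $(\Phi_r)_r$ of $H_0$-invariant functions now yields a class in $\HH(M_Q^m(T')_\pi)$.
In the definite case we simply take ordinary parts.
In the indefinite case we take cycle classes in the continuous \'etale cohomology $H^{2n}(X_{K_{Q,r}T'},\OO(n))$.
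By the Hochschild--Serre spectral sequence $U_Q$ satisfies a monic polynomial over $\OO$ on this group, so ordinary parts are defined.
By Proposition \ref{control} there is a $\tau\in\T^\Sigma$ that kills $M_Q^{2n}(T')$ and does not vanish at $\pi$.
After applying $\tau$ the classes are geometrically trivial.
Their Abel--Jacobi images define an element of $H^1(\Ft,M_Q^{m}(T'))$, which we complete and divide by $\tau$.
The result does not depend on $\tau$.

\begin{Def}
For $J\subset\ZZ$ let
\[
\Omega_{J,r}=\{g\in G_0\mid x_l(g)\equiv1\bmod p^r\ \text{for all}\ l\notin J\},
\]
and let $\Phi_{J,r}\in C_c^\infty(G/T_JT_rN,\Z)$ be the characteristic function of $\Omega_{J,r}N$.
These functions are $H_0$-invariant and trace compatible.
We denote the resulting class by $z_J\in\HH(M/\w_JM)$.
\end{Def}

We call $J\subset\ZZ$ \emph{independent} if it contains no two consecutive indices.

\begin{Pro}\label{relations}
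The following relations hold.
\begin{enumerate}
\item[(R1)] If $k\notin J$ and $J\cup\{k\}$ is independent, then $z_J\equiv a_kz_{J\cup\{k\}}$ modulo $\w_{J\cup\{k\}}$.
\item[(R2)] If $k,k+1\notin J$ and both $J\cup\{k\}$ and $J\cup\{k+1\}$ are independent, then $z_{J\cup\{k\}}+b_{k+1}z_{J\cup\{k+1\}}\equiv0$ modulo $\w_{J\cup\{k,k+1\}}$.
\end{enumerate}
\end{Pro}
\begin{proof}
Let $Y\subset G/N$ be the open set on which no two consecutive $x_l$ vanish.
By Lemma \ref{torsor} and its proof, the map $x$ makes $Y$ a locally trivial $H$-torsor over its image.
Since $\per$ is $H$-invariant with values in a $\Q$-vector space, its value on a function supported in $Y$ depends only on the integral of that function along the fibres of $x$.

Let $D$ be a compact open set of integral tuples satisfying the hypothesis of Lemma \ref{torsor} over each $\OO_v$.
Write $\Phi_D$ for the characteristic function of $\{g\in G_0\mid x(g)\in D\}N$.
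By that lemma the fibre integral of $\Phi_D$ is the characteristic function of $D$.
Let $D'$ arise from $D$ by multiplying the $k$-th coordinate by $\varpi_v$, and suppose that $D'$ satisfies the same hypothesis.
Then $\Phi_{D'}$ and the translate of $\Phi_D$ by $\beta_k(\varpi_v)$ have the same fibre integral.
For $k\in\ZZ$ this gives
\begin{align}\label{shift}
\per(\Phi_{D'})=b_k\per(\Phi_D).
\end{align}

The trace of $\Phi_{J,r}$ to the level of $J\cup\{k\}$ is the part of $\Phi_{J\cup\{k\},r}$ on which $x_k$ is a unit.
Applying \eqref{shift} to the complementary part proves (R1).

For (R2) put $J'=J\cup\{k,k+1\}$.
Neither $k-1$ nor $k+2$ lies in $J'$.
By Lemma \ref{pluecker}, at each point of $\Omega_{J',r}$ one of $x_k$ and $x_{k+1}$ is a unit.
Split $\Omega_{J',r}$ according to whether $(x_k,x_{k+1})$ lies in $\OO_v\times\OO_v^\times$ or in $\OO_v^\times\times\varpi_v\OO_v$.
With \eqref{shift} we get
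\[
z_{J'}=z_{J\cup\{k\}}+b_{k+1}z_{J\cup\{k+1\}}\quad\text{in }\HH(M/\w_{J'}M).
\]
It remains to show that $z_{J'}=0$.
Take $Q=P_k$ and $T'=T_{J'}$, and let $N_k=N\cap L$.
Consider the map
\[
\iota\colon C_c^\infty(G/L'N_Q,\Z)\longrightarrow C_c^\infty(G/T'T_rN,\Z),\qquad
(\iota f)(g)=\sum_{u\in N_k/N_{k,0}}f(gu).
\]
It commutes with $G$, with $T_0$, with $t_Q$ and with the traces in $r$.
By Lemma \ref{presentation} it is given by a correspondence followed by a negative power of $U_B$.
It therefore commutes with $\per$, and induces a Hecke and Galois equivariant map $M_Q^m(T')\to M_B^m(T')$.
By Lemma \ref{pluecker} the set $\Omega_{J',r}$ is right invariant under $L'$.
The characteristic functions of the sets $\Omega_{J',r}N_Q$ are $H_0$-invariant and trace compatible, and $\iota$ maps them to the $\Phi_{J',r}$.
Thus $z_{J'}$ comes from $\HH(M_Q^m(T')_\pi)$, which is zero by Proposition \ref{control} (iii).
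\end{proof}

\section{The leading term in the Hida family}\label{leading}
We show that (R1) and (R2), together with one relation between Hecke operators for each exceptional pair, determine $z_\emptyset$ modulo $\m^{e+1}$.

\subsection{Tate periods and Hecke operators}
The next statement is a form of the Colmez--Greenberg--Stevens formula (cf.~\cite{GS}, \cite{Ding}).
We prove it with traces, in the manner of Wiles \cite{Wi}, so that no Galois representation over the Hecke algebra is needed.

\begin{Pro}\label{CGS}
Suppose that $\chi\circ\alpha_k^\vee=1$, and write $q_k=\varpi_v-\sum_jc_ju_{v,j}$ with $c_j\in E$.
There are $R$-linear endomorphisms $C_j$ of $M$, acting on $M_0$ as the scalars $c_j$, such that on $M$
\[
[\alpha_k^\vee(\varpi_v)]-1=\sum_j\bigl([\alpha_k^\vee(u_{v,j})]-1\bigr)C_j .
\]
\end{Pro}
\begin{proof}
Let $\T$ be the finite $\Lambda$-algebra of endomorphisms of $M_B^m$ generated by $\T^\Sigma$ and $T$.
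By Proposition \ref{control} (ii), the ring $A=\T_\pi$ is local and acts on $M_0$ through its residue field $E$.
Call a homomorphism $\T\to\overline{\Q}_p$ \emph{classical} if it occurs in the image of $M_B^m\otimes\overline{\Q}_p$ in $M_B^m(T_r)\otimes\overline{\Q}_p$ for some $r$.

\emph{Step 1. An element $h\in\T$ that vanishes at all classical points is zero in $A$.}
By Matsushima's formula and Lemma \ref{ordinary} (i), the Hecke action on $M_B^m(T_r)[1/p]$ is semisimple.
So $hM_B^m$ maps to zero in this space for every $r$.
Choose $\tau\in\T^\Sigma$ that does not vanish at $\pi$ and kills $M_B^i$ for $i>m$.
By \eqref{spectral}, a power $\tau^a$ independent of $r$ kills the kernel of $H_0(T_r,M_B^m)\to M_B^m(T_r)$.
Thus every $\Lambda$-linear form on $M_B^m$ maps $\tau^ahM_B^m$ to elements of $\Lambda$ that vanish at all characters of finite order, that is, to zero.
Hence $\tau^ahM_B^m$ is a torsion module.
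As $M$ is free over $R_0$, we get $hM=0$.

\emph{Step 2. The class $q_k$ lifts to $A$.}
Let $\T^{\mathrm{cl}}$ be the quotient of $\T$ by the elements that vanish at all classical points.
By Step 1 it maps to $A$.
Consider the factor $\GL_\nu$ to which $\alpha_k$ belongs, and let $i,i+1$ be the two diagonal positions of this root.
By (A1), compactness and Chebotarev's theorem, the traces of the Galois representations at classical points define a continuous function $\tr\colon\Gal_{\Ft}\to\T^{\mathrm{cl}}$.
We extend it linearly to the group algebra.
The action of $T$ gives characters $\psi_l\colon\Gal_{F_v}\to(\T^{\mathrm{cl}})^\times$ that interpolate the characters $\chi_l\varepsilon^{l-\nu}$ of \eqref{flag}.

Fix $\gamma$ in the inertia group at $v$ with $\varepsilon(\gamma)$ of infinite order.
Put $p_l=\prod_{l'\neq l}(\gamma-\psi_{l'}(\gamma))$.
At a classical point the $\psi_l(\gamma)$ are distinct, and $p_l$ acts as a non-zero multiple of the projector onto the $l$-th eigenline of $\gamma$.
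For $s\in\Gal_{\Ft}$ consider the continuous function
\[
c(g)=\tr(s\,p_{i+1}\,g\,p_i),\qquad g\in\Gal_{F_v}.
\]
At a classical point, $c(g)$ is a constant times the $(i+1,i)$ entry of the triangular matrix of $g$ in an eigenbasis of $\gamma$.
Therefore
\[
c(gg')=\psi_{i+1}(g)c(g')+c(g)\psi_i(g')
\]
holds in $\T^{\mathrm{cl}}$.
At $\pi$ this matrix entry is not identically zero.
The Galois representation at $\pi$ is semisimple, so the trace form on the algebra that it spans is non-degenerate.
We may thus choose $s$ such that the constant at $\pi$ is non-zero.
Let $\mu\colon F_v^\times\to A^\times$ be the character $y\mapsto[\alpha_k^\vee(y)]$.
Then $c/\psi_i$ defines a class in $H^1(F_v,A(\varepsilon\mu^{-1}))$ that lifts a non-zero multiple of $q_k$.

\emph{Step 3. Conclusion.}
Let $\mathfrak a\subset\m_A$ be the ideal generated by $\mu(\varpi_v)-1$ and the $\mu(u_{v,j})-1$.
Then $\mu-1$ defines a homomorphism $F_v^\times\to\mathfrak a/\m_A\mathfrak a$.
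Put $A'=A/(\m_A\mathfrak a+\m_A^a)$, with $a$ so large that $\mathfrak a/\m_A\mathfrak a$ injects into $A'$.
Twist the exact sequence
\[
0\longrightarrow\mathfrak a/\m_A\mathfrak a\longrightarrow A'\longrightarrow A'/\mathfrak aA'\longrightarrow0
\]
by $\varepsilon\mu^{-1}$.
Up to sign, the connecting map on $H^1$ is reduction to $E(1)$ followed by cup product with $\mu-1$.
It kills the class from Step 2.
By local class field theory $(\mu-1)(q_k)=0$, which means that
\[
\mu(\varpi_v)-1\equiv\sum_jc_j\bigl(\mu(u_{v,j})-1\bigr)\pmod{\m_A\mathfrak a}.
\]
By Nakayama's lemma the $\mu(u_{v,j})-1$ generate $\mathfrak a$.
So the congruence becomes an equality after changing the $c_j$ by elements of $\m_A$.
\end{proof}

\subsection{Linear algebra with augmentation ideals}
For $k\in\ZZ$ let $I_k\subset R$ be the ideal generated by $a_k$ and $\w_k$.
The map $y\mapsto[\beta_k(y)]-1$ identifies $F_v^\times\widehat\otimes E$ with $I_k/\m I_k$.
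We write $\beta_k(q)\in\m/\m^2$ for the image of an element $q$.
For $J\subset\ZZ$ put $I_J=\bigotimes_{k\in J}I_k$, with tensor products over $R$.

\begin{Lem}\label{tuples}
Let $J,J'\subset\ZZ$ be disjoint, and let $M'=M/\w_{J'}M$.
Then $\Tor_i^R(I_J,M')=0$ for $i>0$.
Moreover, $I_J\otimes_RM'$ is the module of tuples $(y_D)_{D\subset J}$ with $y_D\in M'/\w_DM'$ such that $y_D\equiv a_ky_{D\cup\{k\}}$ for all $k\in J\setminus D$.
\end{Lem}
\begin{proof}
Consider the complex
\[
R\oplus R/\w_k\longrightarrow R/\w_k,\qquad(y,y')\longmapsto y-a_ky',
\]
in degrees $0$ and $1$.
It is a resolution of $I_k$, via $a_k\mapsto(a_k,1)$ and $w_{k,j}\mapsto(w_{k,j},0)$.
Different $k$ involve disjoint sets of variables.
So the tensor product $\mathcal C$ of these complexes over $k\in J$ is a resolution of $I_J$.
Its terms are sums of modules $R/\w_D$ with $D\subset J$.
Since $M$ is free over $R_0$, they have no higher $\Tor$ with $M'$.
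Thus $\mathcal C\otimes_RM'$ computes $I_J\otimes_R^{\mathbf L}M'$.
The first lives in degrees $\geq0$ and the second in degrees $\leq0$.
Both are therefore concentrated in degree $0$, and $H^0(\mathcal C\otimes_RM')$ is the stated module of tuples.
\end{proof}

\begin{Pro}\label{algebra}
Suppose that elements $y_J\in M/\w_JM$ are given for all independent $J\subset\ZZ$, and that they satisfy (R1) and (R2).
Then
\[
y_\emptyset\equiv(-1)^e\prod_{k\in S}\beta_k(q_{[k]})\cdot y_S\pmod{\m^{e+1}M}.
\]
\end{Pro}
\begin{proof}
For independent $J$, Lemma \ref{tuples} turns the tuple $(y_D)_{D\subset J}$ into an element of $I_J\otimes_RM$.
Let
\[
\lambda_J\in I_J\otimes_RM_0=\bigotimes_{k\in J}(F_v^\times\widehat\otimes E)\otimes_EM_0
\]
be its reduction.
Multiplication sends $\lambda_J$ to the class of $y_\emptyset$ in $\m^{|J|}M/\m^{|J|+1}M$.
Applying $-\ord_v$ to every factor sends $\lambda_J$ to the class $\bar y_J\in M_0$ of $y_J$.

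Let $J$ and $k$ be as in (R2).
We claim that there is a $\kappa\in I_J\otimes_RM_0$ with
\begin{align}\label{exchange}
\lambda_{J\cup\{k\}}=q_k\otimes\kappa,\qquad\lambda_{J\cup\{k+1\}}=-q_k\otimes\kappa .
\end{align}
Put $W=I_J\otimes_RM$ and $\w=\w_{\{k,k+1\}}$.
By Lemma \ref{tuples}, the Koszul complex of the $w_{k,j}$ and $w_{k+1,j}$ on $W$ has no higher homology.
So these elements form a $W$-regular sequence.
As $D$ runs over the subsets of $J$, the tuples $(y_D)$, $(y_{D\cup\{k\}})$ and $(y_{D\cup\{k+1\}})$ define elements
\[
\xi\in W,\qquad\xi_k\in W/\w_kW,\qquad\xi_{k+1}\in W/\w_{k+1}W.
\]
By (R2) there is a $\zeta\in W$ that lifts $\xi_{k+1}$ and such that $-b_{k+1}\zeta$ lifts $\xi_k$.
By (R1) we can write
\begin{align}\label{twoways}
\xi=-a_kb_{k+1}\zeta+\sum_jw_{k,j}\zeta_j=a_{k+1}\zeta+\sum_jw_{k+1,j}\zeta'_j
\end{align}
with $\zeta_j,\zeta'_j\in W$.
Now $a_{k+1}+a_kb_{k+1}=1-[\alpha_k^\vee(\varpi_v)]$, and $[\alpha_k^\vee(u_{v,j})]-1\equiv w_{k,j}+w_{k+1,j}$ modulo $\w^2$.
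Comparing the two expressions in \eqref{twoways} and using Proposition \ref{CGS}, we find
\[
\sum_jw_{k,j}(\zeta_j+C_j\zeta)+\sum_jw_{k+1,j}(C_j\zeta-\zeta'_j)\in\w^2W.
\]
By regularity, $\zeta_j\equiv-C_j\zeta$ and $\zeta'_j\equiv C_j\zeta$ modulo $\w W$.
Read as tensors in $I_k\otimes_RW$ and $I_{k+1}\otimes_RW$, the two expressions in \eqref{twoways} represent the tuples for $J\cup\{k\}$ and $J\cup\{k+1\}$.
Let $\kappa$ be the reduction of $\zeta$.
Since $a_k$ and $a_{k+1}$ correspond to $-\varpi_v$, the two tensors reduce to $(\varpi_v-\sum_jc_ju_{v,j})\otimes\kappa$ and to its negative.
This proves \eqref{exchange}.

Now consider the independent sets that contain one element of each exceptional pair.
In each maximal interval of $\ZZ$, such a set takes the smaller element from some initial pairs and the larger element from the remaining pairs.
Any two of these sets are connected by exchanges as in \eqref{exchange}, each within an exceptional pair, and every pair occurs in some exchange.
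If we index the tensor factors by the pairs, the tensors of all these sets therefore agree up to sign.
Hence $\lambda_S$ is divisible by $q_{[k]}$ in the $k$-th factor for every $k\in S$.
It follows that $\lambda_S=\bigotimes_{k\in S}q_{[k]}\otimes y$ for some $y\in M_0$.
Applying $-\ord_v$ to every factor gives $y=(-1)^e\bar y_S$, and multiplying out gives the result.
\end{proof}

Let $\bar z_S\in\HH(M_0)$ be the reduction of $z_S$.

\begin{Thm}\label{Hida}
In $\HH(M/\m^{e+1}M)$ we have
\[
z_\emptyset=(-1)^e\prod_{k\in S}\beta_k(q_{[k]})\cdot\bar z_S .
\]
\end{Thm}
\begin{proof}
The tuples that satisfy (R1) and (R2) form a module $W$.
It is the kernel of an equivariant map between finite sums of quotients of $M$.
By Proposition \ref{relations} and left exactness, the $z_J$ come from an element of $\HH(W)$.
Proposition \ref{algebra} says that two equivariant maps $W\to M/\m^{e+1}M$ are equal.
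Apply $\HH$ to them.
\end{proof}

\section{Applications}\label{applications}

\subsection{Anticyclotomic periods and cycles}
Let $\VV$ be the dual of the multiplicity space of $\pi$ in $\varinjlim H^m(X\otimes\overline{\Q},E(d))^\vee$, the limit being over all levels.
A vector $\varphi\in\pi$ of level $K^\Sigma K$ defines a map $\varphi_\ast\colon H^m(X_K\otimes\overline{\Q},E(d))\to\VV$.
In the definite case $\VV=E$, and $\varphi_\ast$ is evaluation of the automorphic form $\varphi$.
In the indefinite case $\VV$ is a Galois representation of weight $-1$, and $\Gal_{\Ft}$ acts on $\Gamma$ by translations through the reciprocity law of $\mathrm U(1)$.

Let $\eta$ be a character of $\Gamma$ of finite order.
Weight the fundamental cycle of $X^{\mathbf H}_{K_H}$ by $\vol(K_H)\cdot\eta\circ\det$ for small $K_H$, push it forward and apply $\varphi_\ast$.
This gives
\[
\PP_\eta(\varphi)\in\HH(\VV\otimes\eta).
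\]
In the definite case it is the Gan--Gross--Prasad period of $\varphi$ twisted by $\eta$.
In the indefinite case it is the Abel--Jacobi class of the twisted diagonal cycle, defined with a Hecke operator as in Section \ref{families}.

Fix additive characters of the fields $F_v$ and a Whittaker model of $\pi_\Sigma$.
For a smooth unitary character $\eta$ of $F_\Sigma^\times=\prod_{v\in\Sigma}F_v^\times$, let $\Psi_\eta$ be the product over $\Sigma$ of the Rankin--Selberg integrals at $s=1/2$, twisted by $\eta$.
They converge because $\pi_\Sigma$ is tempered.
The functional $\Psi_\eta$ is a basis of $\Hom_H(\pi_\Sigma\otimes\eta,\C)$ (\cite{JPSS}, \cite{AGRS}).
Fix a $K^\Sigma$-invariant vector $\varphi^\Sigma\in\pi^\Sigma$.
There is then a unique $\PP_\eta^\Sigma\in\HH(\VV\otimes\eta)\otimes\overline{\Q}_p$ with
\begin{align}\label{factor}
\PP_\eta(\varphi^\Sigma\otimes f)=\Psi_\eta(f)\cdot\PP_\eta^\Sigma\qquad\text{for all }f\in\pi_\Sigma.
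\end{align}

In terms of Tate's local $\gamma$-factors, put
\[
\EE(\eta)=\prod_{v\in\Sigma}\ \prod_{i+j\geq n+2}\gamma(i+j-n-1,\chi'_{v,i}\chi''_{v,j}\eta_v)^{-1}.
\]
Let $\eta$ be unramified.
Each index in $S$ contributes a factor $(1-\eta_v(\varpi_v)^{-1})/(1-\eta_v(\varpi_v)|\varpi_v|)$, up to an $\varepsilon$-factor.
All other factors are finite and non-zero at $\eta=1$, because $\chi$ is unit-valued.
So the limit over unramified characters
\[
\EE^\ast=\lim_{\eta\to1}\ \EE(\eta)\prod_{v\in\Sigma}\bigl(1-\eta_v(\varpi_v)^{-1}\bigr)^{-e_v}
\]
exists and is non-zero.

Fix an ordinary vector $\varphi_\Sigma\in\pi_\Sigma$, of level $K_{r_0}$ say.
Let $\eta$ be a smooth character of $F_\Sigma^\times$, and write $\eta'(g)=\eta(\det g')$.
Suppose that $\eta'$ is trivial on $T_JT_r$ and that $r\geq r_0$.
By Lemma \ref{presentation}, the vector $\varphi_\Sigma$ defines a $G$-map $C_c^\infty(G/T_JT_rN)\to\pi_\Sigma$.
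Let $f_{J,\eta}$ be the image of $\eta'\Phi_{J,r}$.
It does not depend on $r$.

\begin{Lem}\label{zeta}
There are $c\in\C^\times$ and $a\in F_\Sigma^\times$ such that
\[
\Psi_\eta(f_{\emptyset,\eta})=c\,\eta(a)\,\EE(\eta)\quad\text{for all unitary }\eta,\qquad\Psi_1(f_{S,1})=c\,\EE^\ast .
\]
\end{Lem}
\begin{proof}
The vector $f_{\emptyset,\eta}$ is the image of the section $f(y)=\sum_{t\in T/T_r}(\eta'\Phi_{\emptyset,r})(yt)\chi(t)$ of $\Ind_B^G\chi$.
This section is supported in the open $H$-orbit of $G/B$, where no $x_k$ vanishes.
Let $y_0\in G/N$ lie over that orbit, and choose $t_0\in T$ with $x(y_0t_0)=(1,\dots,1)$.
By Lemma \ref{torsor},
\[
\int_Hf(h^{-1}y_0)\,\eta(\det h)\,dh=\chi(t_0)\,\eta'(y_0t_0).
\]
We now apply Theorem 1.6 (b) of Li, Liu, Su and Sun \cite{LLSS}, reversing the order of the characters because they induce from the lower triangular subgroup.
It says that, for a suitable $y_0$, the integral over the open orbit equals $\EE(\eta)^{-1}$ times the Rankin--Selberg integral of $f$, up to a constant and a fixed power of $\eta(-1)$ at each prime.
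The theorem is stated for a non-empty open set of unramified twists of $\chi$ and $\eta$.
Our section varies regularly with these twists.
So does each coefficient of the Rankin--Selberg integral, viewed as a Laurent series in the $\eta_v(\varpi_v)$.
The identity therefore holds for all twists.
The Whittaker functional of $\Ind_B^G\chi$ is unique and so factors through $\pi_\Sigma$.
This proves the first formula.

For unramified $\eta$, consider the functional that sends $\Phi$ to the value of $\Psi_\eta$ on the image of $\eta'\Phi$.
It is $H$-invariant and compatible with traces.
For $k\in S$, translation by $\beta_k(\varpi_v)$ multiplies it by $\eta_v(\varpi_v)^{-1}$.
The proof of (R1) thus gives
\[
\Psi_\eta(f_{\emptyset,\eta})=\prod_{v\in\Sigma}\bigl(1-\eta_v(\varpi_v)^{-1}\bigr)^{e_v}\cdot\Psi_\eta(f_{S,\eta}).
\]
Here $f_{S,\eta}=f_{S,1}$, and we let $\eta$ tend to $1$.
\end{proof}

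Put $\varphi=\varphi^\Sigma\otimes\varphi_\Sigma$, and enlarge $E$ so that it contains $c$ and $\EE^\ast$.
Let $\Gamma_r$ be the quotient of $\Gamma$ by the image of $\prod_v(1+p^r\OO_v)$.
The projection and $g\mapsto\det g'$ define maps
\begin{align}\label{twist}
X_{K_r}\longrightarrow X_{K_{r_0}}\times\Gamma_r.
\end{align}
Push the ordinary classes of the $\per(\Phi_{\emptyset,r})$ forward along these maps, apply $\varphi_\ast$ and pass to the limit.
Dividing by $c$ and by the image of $a$ in $\Gamma$, we obtain
\[
\Theta\in\HH(\VV\otimes_\OO\OO[[\Gamma]]).
\]
Up to normalization, this is the open orbit construction of \cite{Loe} and \cite{Liu}.

\begin{Thm}\label{main}
Assume (Ord).
In both the definite and the indefinite case the following holds.
\begin{enumerate}
\item[(i)] For every character $\eta$ of $\Gamma$ of finite order, $\Theta(\eta)=\EE(\eta)\cdot\PP_\eta^\Sigma$.
\item[(ii)] The element $\Theta$ vanishes modulo $I^e$.
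Its class modulo $I^{e+1}$ is
\[
\LI(\pi)\cdot\EE^\ast\cdot\PP_1^\Sigma\ \in\ \HH(\VV)\otimes_EI^e/I^{e+1}.
\]
\end{enumerate}
\end{Thm}
\begin{proof}
Push $\per(gK_r)$ forward along \eqref{twist}, and apply $\varphi_\ast$ and $\eta$.
The result is $\eta'(g)\PP_\eta(g\varphi)$.
Hence
\[
c\,\eta(a)\,\Theta(\eta)=\PP_\eta(\varphi^\Sigma\otimes f_{\emptyset,\eta}),\qquad
\varphi_\ast(\bar z_S)=\PP_1(\varphi^\Sigma\otimes f_{S,1}).
\]
By \eqref{factor} and Lemma \ref{zeta}, the first equality gives (i), and the second gives $\varphi_\ast(\bar z_S)=c\,\EE^\ast\PP_1^\Sigma$.

The maps \eqref{twist} and $\varphi_\ast$ induce a Galois equivariant map $M_B^m\to\VV\otimes_\OO\OO[[\Gamma]]$.
It carries the action of $t\in T$ to multiplication by $\chi(t)[\rec(\det t')]$.
Modulo $I$ it is the Hecke equivariant map $\varphi_\ast$.
It therefore induces a map
\[
M/\m^{e+1}M\longrightarrow\VV\otimes_E\OO[[\Gamma]][1/p]/I^{e+1},
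\]
which sends $z_\emptyset$ to $c\,[\rec(a)]\,\Theta$.
For odd $k\leq 2n$, the first component of $\beta_k(y)$ has determinant $y^{-1}$.
So $\beta_k(q_{[k]})$ is carried to $-\rec_v(q_{[k]})\in I/I^2$.
Since $[\rec(a)]\equiv1$ modulo $I$, part (ii) follows from Theorem \ref{Hida}.
\end{proof}

In the indefinite case $\VV$ has no Galois invariants.
So $\HH(\VV)\otimes I^e/I^{e+1}$ injects into the cohomology modulo $I^{e+1}$, and no information is lost in (ii).

\subsection{The $p$-adic $L$-function}
Suppose that we are in the definite case and that $\Hom_{\mathbf H(F_v)}(\pi_v,\C)\neq0$ for all finite $v$.
When $\Pi$ has root number $+1$, this is arranged by the choice of $V_n$ and $\pi$ (see \cite{Liu}, \S2).
Write $L^\Sigma(s,\Pi,\eta)$ for the Rankin--Selberg $L$-function of $\Pi'\times\Pi''$, twisted by $y\mapsto\eta(y/\bar y)$, without the factors above $\Sigma$ and infinity.

The contragredient $\pi^\vee$ also satisfies (Ord), and we mark its objects with a check.
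Its Galois representations are twists of the duals of those of $\pi$.
So it has the same numbers $e_v$ and the same $\LI$-invariant.

The Ichino--Ikeda formula, proved in \cite{BLZZ}, expresses $\PP_\eta(\varphi)\check\PP_{\eta^{-1}}(\check\varphi)$ as the central $L$-value times a product of normalized local periods, up to a non-zero constant independent of $\eta$.
At $\Sigma$, the unnormalized local period is a constant multiple of $\Psi_\eta\check\Psi_{\eta^{-1}}$ (\cite{Zh}, Proposition 4.10).
Outside $\Sigma$ the character $\eta$ is unramified, and it is trivial at non-split places.
We may therefore choose $K^\Sigma$, $\varphi^\Sigma$ and $\check\varphi^\Sigma$ so that the normalized local periods outside $\Sigma$ are non-zero and independent of $\eta$ (\cite{Liu}, \S2).
With this choice there is an $\Omega_\Pi\in\C^\times$ such that, for all $\eta$,
\begin{align}\label{II}
\PP_\eta^\Sigma\cdot\check\PP_{\eta^{-1}}^\Sigma=L^\Sigma(1/2,\Pi,\eta)/\Omega_\Pi.
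\end{align}
Put $L_p(\Pi)=\Theta\cdot\check\Theta^\dagger$, where $\dagger$ is induced by inversion on $\Gamma$.
Up to normalization, this is the $p$-adic $L$-function of \cite{Liu} and \cite{LS}.

\begin{Thm}\label{Lfunction}
The measure $L_p(\Pi)$ is the unique element of $\OO[[\Gamma]][1/p]$ with
\[
L_p(\Pi)(\eta)=\EE(\eta)\check\EE(\eta^{-1})\cdot\frac{L^\Sigma(1/2,\Pi,\eta)}{\Omega_\Pi}
\]
for all $\eta$ of finite order.
It lies in $I^{2e}$, and
\[
L_p(\Pi)\equiv(-1)^e\,\LI(\pi)^2\cdot\EE^\ast\check\EE^\ast\cdot\frac{L^\Sigma(1/2,\Pi,1)}{\Omega_\Pi}\pmod{I^{2e+1}}.
\]
\end{Thm}
\begin{proof}
Apply Theorem \ref{main} to $\pi$ and to $\pi^\vee$, and use \eqref{II}.
The involution $\dagger$ acts on $I^e/I^{e+1}$ by $(-1)^e$.
\end{proof}

\subsection{Symmetric powers of elliptic curves}
We do not know that $\LI(\pi)\neq0$ in general.
In the following case it is a consequence of transcendence theory.

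Let $A'$ and $A''$ be modular elliptic curves over $F$ with split multiplicative reduction at all $v\in\Sigma$.
Let $q_v$ be the Tate period of $A''$ at $v$.
By Newton and Thorne \cite{NT}, the symmetric powers $\Sym^{n-1}A'$ and $\Sym^nA''$ are automorphic.
Let $\Pi'$ and $\Pi''$ be their base changes to $\Ft$.
They are cuspidal because they are Steinberg above $\Sigma$.

\begin{Cor}
Let $\pi$ have base change $\Pi'\boxtimes\Pi''$.
Then $e=n|\Sigma|$ and
\[
\LI(\pi)=\prod_{v\in\Sigma}\left(\frac{\rec_v(q_v)}{\ord_v(q_v)}\right)^{n}\neq0.
\]
So $\Theta$ vanishes to order exactly $n|\Sigma|$ if and only if $\PP_1^\Sigma\neq0$.
In the situation of Theorem \ref{Lfunction}, the measure $L_p(\Pi)$ vanishes to order exactly $2n|\Sigma|$ if and only if $L(1/2,\Pi'\times\Pi'')\neq0$.
\end{Cor}
\begin{proof}
Here $\chi=1$, so the exceptional pairs at $v$ are $\{2i-1,2i\}$ for $1\leq i\leq n$.
They belong to the simple roots of $\GL_{n+1}$.
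In the $n$-th symmetric power of the Tate module of $A''$, each extension between neighbouring graded pieces is a non-zero multiple of the Kummer class of $q_v$.
This gives the formula for $\LI(\pi)$.

The symmetric algebra of $\Gamma\otimes E$ is a domain, so it remains to show that $\rec_v(q_v)\neq0$.
Choose $u\in\mathrm U(1)(F)$ that is a unit outside $v$ and has $h=\ord_v(u)>0$.
Embed $u$ diagonally in $F_\Sigma^\times$, and $q_v$ in the factor at $v$.
If $\rec_v(q_v)=0$, then $q_v^hu^{-\ord_v(q_v)}$ lies in the kernel of $\prod_{v'\in\Sigma}\OO_{v'}^\times\to\Gamma$.
This kernel is finite, so $q_v$ is algebraic.
But the $j$-invariant of $A''$ is algebraic as well, which contradicts the theorem of \cite{BDGP}.

The remaining claims follow from Theorems \ref{main} and \ref{Lfunction}, since the omitted local $L$-factors are finite and non-zero at $s=1/2$.
\end{proof}

\end{document}
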